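# Recurrence *versus* transience in the plane: tail criteria for classical and persistent random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the type of every genuinely two-dimensional random walk from the truncated moments of its increment. The walk is recurrent if and only if $\int_{|\theta|\le1}d\theta/h(\theta)=\infty$, where $h(\theta)$ is the truncated second moment plus the modulus of the truncated mean of the increment projected on $\theta$. No moment, symmetry, unimodality or regular variation is assumed. The analogous statement is false on the line, where Shepp constructed recurrent walks with arbitrarily heavy tails. We obtain a criterion of the same kind for walks that run along segments drawn from a finite Markov chain. For the persistent random walks on $\mathbb Z^2$ built from a quadruple infinite comb, it is a single series in the tails of the persistence times. In particular, a directionally reinforced random walk with persistence time $\tau$ is recurrent if and only if $\sum_n \mathbb E[\tau\wedge n]/(n\,\mathbb E[(\tau\wedge n)^2])=\infty$.

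**Key words.** Persistent random walk · Directionally reinforced random walk · Variable length Markov chain · Planar random walk · Recurrence · Transience · Truncated moments

**Mathematics Subject Classification.** 60G50 · 60J10 · 60K15 · 60E10

## 1 Introduction

The type of a random walk $Z_n=Y_1+\dots+Y_n$ with i.i.d. increments is decided by the criterion of Chung and Fuchs [4]. That criterion involves the characteristic function, which depends on the arithmetic of the jumps as well as on their size. On the line this dependence cannot be removed: a symmetric walk may be recurrent and have arbitrarily heavy tails [14]. We show that in the plane it can be removed, for classical random walks and for walks with a memory of variable length.

### 1.1 VLMC and persistent random walks in the plane

Consider a walker on $\mathbb Z^2$ whose unit steps are coded by the letters $\mathtt e,\mathtt n,\mathtt w,\mathtt s$. Suppose that its past ends with a letter $\ell'$ followed by $n$ copies of another letter $\ell$. It then changes direction with probability $\alpha_n(\ell',\ell)$, and the law of the new direction may also depend on $(n,\ell',\ell)$. The steps form a Variable Length Markov Chain (VLMC) whose context tree is the *quadruple infinite comb* [3].

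We assume that all runs are almost surely finite. The position $S$ is the *persistent random walk*, and the sequence $Z$ of its turning points is the *skeleton*. The Directionally Reinforced Random Walk (DRRW) of [10] is the special case where the lengths of runs are i.i.d. and each new direction is uniform among the three others.

On $\mathbb Z$, Cénac, de Loynes, Le Ny and Offret [2] read the type of $S$ from the tails of the persistence times, by means of a theorem of Erickson [5]. They presented this as a first step towards anisotropic walks in higher dimension. Their argument uses the order of the line, where recurrence of $S$ amounts to oscillation of the skeleton.

### 1.2 Overview of the results

Let $Y$ be a stationary increment of the skeleton, let $\chi(s)=\max(-1,\min(s,1))$, and set
$$h(\theta)=\mathbb E\big[\chi(\theta\cdot Y)^2\big]+\big|\mathbb E[\chi(\theta\cdot Y)]\big|,\qquad W(\theta)=\mathbb E\big[|Y|;\,|\theta\cdot Y|\le1\big].\tag{1.1}$$
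Theorem 3.1 states that, for a genuinely two-dimensional walk,
$$Z\text{ is recurrent}\iff\int_{|\theta|\le1}\frac{d\theta}{h(\theta)}=\infty,\qquad S\text{ is recurrent}\iff\int_{|\theta|\le1}\frac{W(\theta)}{h(\theta)}\,d\theta=\infty .$$
The jumps may have arbitrary laws on $\mathbb R^2$, so the first equivalence covers every genuinely two-dimensional classical random walk. For the quadruple comb, both integrals reduce to series in the tails of the lengths of runs (Theorem 3.2).

The mechanism is as follows. Arithmetic can only matter at the scales where the large jumps carry a fixed share of the truncated variance. Across each such scale, that variance is multiplied by a constant larger than one. In the plane this growth makes the total contribution of these scales finite, whatever the law. At the other scales the characteristic function is controlled by $h$.

### 1.3 Related results

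Flatto and Pitt [7] pointed out the difficulty of turning the Fourier criterion into a condition on the step distribution. On the line, Shepp [13] did so for symmetric unimodal laws and showed in [14] that unimodality cannot be dropped. In the plane, Sandrić [12] obtained tail criteria for Lévy and Lévy-type processes under radial symmetry and quasi-unimodality. Bäumler [1] treats symmetric lattice walks under pointwise power bounds. Griffin [8] gives an integral test for the related question of the rate of escape, for a class of laws containing stable domains of attraction. Up to a factor two, $h(\theta)$ is the function attached by Pruitt [11] to $\theta\cdot Y$.

It was conjectured in [10] that a planar DRRW has the type of its embedded random walk. Siegmund-Schultze and von Weizsäcker [15] introduced *polygonal recurrence*, which is the recurrence of $S$ when $Z$ is a classical random walk. They proved that DRRW are transient in dimension at least three, and gave a planar counterexample in which persistence times may vanish. Cénac, de Loynes, Offret and Rousselle [3] gave one with positive persistence times. They also obtained a general sufficient Fourier condition for recurrence, and necessary and sufficient Fourier and series conditions when the skeleton has independent symmetric coordinates. Those conditions involve characteristic functions or convolution powers.

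To our knowledge, no criterion in terms of truncated moments was known in the generality considered here, even for symmetric random walks on $\mathbb Z^2$.

Several of our tools are classical. The concentration inequalities and the convexity argument applied to large jumps are in the manner of Esseen [6]. The tilted local estimate follows Stone [16]. Zero-one laws and lower bounds on the number of visits are combined in a similar way in [3, 15].

### 1.4 Outline of the article

Section 2 describes the model. Section 3 states the criteria and derives them from two propositions, which are proved in Section 4. Section 5 contains comparison and perturbation results.

## 2 Settings and assumptions

We write $f\lesssim g$ when $f\le Cg$ for a constant $C$ depending only on the law of the walk and on fixed radii, and $f\asymp g$ when $f\lesssim g\lesssim f$. The closed centred disc of radius $r$ is $B(r)$, the area of $A$ is $|A|$, and $du$ is arc length on the unit circle.

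### 2.1 Non-degeneracy hypothesis

Let $(C_n)$ be an irreducible Markov chain on a finite set, with kernel $P$ and invariant law $\pi$. Each *edge* $e=(a,b)$, that is, each pair with $P(a,b)>0$, carries a law $\mu_e$ on $\mathbb R^2$. Given the chain, the jumps $Y_n$ are independent with laws $\mu_{(C_{n-1},C_n)}$. The skeleton is $Z_n=Y_1+\dots+Y_n$, and $S$ runs along the segments $[Z_{n-1},Z_n]$. The variable $Y$ in (1.1) has law
$$\mu=\sum_{a,b}\pi(a)P(a,b)\,\mu_{(a,b)}.$$

A classical random walk corresponds to a chain with one state. For the quadruple comb, $C_n$ is the pair formed by the directions of the $n$th and $(n+1)$th runs, restricted to a closed irreducible class [3].

We call $Z$ *recurrent* if $\liminf|Z_n|<\infty$ a.s., and *transient* if $|Z_n|\to\infty$ a.s. The same words apply to $S$, with $|Z_n|$ replaced by the distance from $0$ to $[Z_{n-1},Z_n]$.

The excursions of the chain from a state $a$, together with their jumps, are i.i.d. Let $\nu_a$ be the law of the displacement during one excursion. The random walk with step law $\nu_a$ is the *embedded random walk* at $a$.

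**Assumption 2.1** (two-dimensionality). *For some state $a$, the law $\nu_a$ is not carried by a line through the origin.*

This assumption is in force throughout. It then holds at every state. Indeed, suppose that $\nu_b$ is carried by such a line. The displacement along any closed path from $b$ then lies on that line a.s. Inserting an excursion from $a$ into a closed path through $a$ and $b$ shows that $\nu_a$ is carried by the same line. The assumption also implies that $\mu$ is not carried by a line through the origin.

### 2.2 Truncated moments and embedded random walks

Set
$$Q(\theta)=\mathbb E[\chi(\theta\cdot Y)^2],\quad M(\theta)=\mathbb E[\chi(\theta\cdot Y)],\quad G(\theta)=\mathbb P(|\theta\cdot Y|>1),\quad\psi(\theta)=\mathbb E[1-\cos(\theta\cdot Y)],$$
so that $h=Q+|M|$. Since $1-\cos s\ge s^2/5$ on $[-3,3]$,
$$(Q-G)/5\le\psi\le2Q.\tag{2.1}$$
Finally, let $\Psi_a(\theta)=\int(1-e^{i\theta\cdot x})\,\nu_a(dx)$.

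**Lemma 2.1** (embedded walks). *There is a disc $\Delta=B(r_0)$, with $0<r_0\le1$, on which $W\gtrsim1$ and, for every state $a$,*
$$\operatorname{Re}\Psi_a(\theta)\gtrsim\psi(\theta)\gtrsim|\theta|^2,\qquad\big|\Psi_a(\theta)+iM(\theta)/\pi(a)\big|\lesssim Q(\theta).$$

*Proof.* The restrictions of $\mu$ and $\nu_a$ to a large disc have positive definite matrices of second moments. Near the origin, this gives $W\gtrsim1$, $\psi\gtrsim|\theta|^2$ and $\operatorname{Re}\Psi_a\gtrsim|\theta|^2$.

Let $\varphi_e$ be the characteristic function of $\mu_e$. If $e_1,\dots,e_N$ are the edges of an excursion from $a$, then $\Psi_a=\mathbb E[1-\prod_j\varphi_{e_j}]$. Every edge is used with positive probability, so $\operatorname{Re}\Psi_a\gtrsim1-|\varphi_e|^2$ for all $e$. Choose $r$ with $\mu_e(B(r))\ge1/2$ and integrate
$$1-\cos(\theta\cdot y)\le2\big(1-\cos(\theta\cdot(y-y'))\big)+(\theta\cdot y')^2$$
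against $\mu_e\otimes\mu_e$ over $|y'|\le r$. We get
$$1-\operatorname{Re}\varphi_e\le4(1-|\varphi_e|^2)+2r^2|\theta|^2\lesssim\operatorname{Re}\Psi_a .$$
Summing over $e$ gives $\psi\lesssim\operatorname{Re}\Psi_a$.

Next, $|\varphi_e-1|^2\le2(1-\operatorname{Re}\varphi_e)\lesssim Q$. Hence
$$\Big|\prod_j\varphi_{e_j}-1-\sum_j(\varphi_{e_j}-1)\Big|\le\sum_{j<k}|\varphi_{e_j}-1|\,|\varphi_{e_k}-1|\lesssim N^2Q .$$
We have $\mathbb E[N^2]<\infty$, and an excursion uses the edge $(a',b')$ on average $\pi(a')P(a',b')/\pi(a)$ times. Therefore $\Psi_a=\mathbb E[1-e^{i\theta\cdot Y}]/\pi(a)+O(Q)$. We conclude with $|e^{is}-1-i\chi(s)|\le3\chi(s)^2$. ∎

For $x\in\mathbb R^2$, let $\Lambda_x=\{\theta\in\Delta:|\theta\cdot x|\le1\}$. Then $|\Lambda_x|\asymp1/(1+|x|)$, and for $f\ge0$,
$$\int_\Delta Wf\,d\theta=\int\mu(dx)\,|x|\int_{\Lambda_x}f\,d\theta.\tag{2.2}$$
The same computation on any disc shows that $W$ is locally integrable.

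## 3 Recurrence and transience

### 3.1 The criteria

Introduce
$$J_Z=\int_{|\theta|\le1}\frac{d\theta}{h(\theta)},\qquad J_S=\int_{|\theta|\le1}\frac{W(\theta)}{h(\theta)}\,d\theta .$$
Since $h$ is continuous and positive off the origin, their convergence does not depend on the radius of the disc.

**Theorem 3.1** (type of a planar walk).

1. *The skeleton $Z$ and the embedded random walks are recurrent if $J_Z=\infty$, and transient otherwise.*
2. *The walk $S$ is recurrent if $J_S=\infty$, and transient otherwise.*

For a classical random walk, $1/h(\theta)$ is comparable to the mean exit time from the strip $\{|\theta\cdot x|\le1\}$ by [11]. Recurrence thus means that this mean exit time is not locally integrable in $\theta$.

For the quadruple comb, the averaged tail of the runs in direction $\ell$ is
$$\mathcal T_\ell(n)=\sum_{\ell'}\pi(\ell',\ell)\prod_{k=1}^{n-1}\big(1-\alpha_k(\ell',\ell)\big).$$
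Define
$$\Theta_1(m)=\sum_{k\le m}(\mathcal T_{\mathtt e}+\mathcal T_{\mathtt w})(k),\quad D_1(m)=\sum_{k\le m}(\mathcal T_{\mathtt e}-\mathcal T_{\mathtt w})(k),\quad V_1(m)=\sum_{k\le m}(2k-1)(\mathcal T_{\mathtt e}+\mathcal T_{\mathtt w})(k).$$
Define $\Theta_2,D_2,V_2$ in the same way from $\mathtt n$ and $\mathtt s$, and let
$$a_i(n)=\min\big\{m\ge1:\ n\,(V_i(m)+m|D_i(m)|)\le m^2\big\}.$$

**Theorem 3.2** (series criterion). *For the quadruple comb, $S$ is recurrent if and only if*
$$\sum_{n\ge1}\frac{\Theta_1(a_1(n))+\Theta_2(a_2(n))}{a_1(n)\,a_2(n)}=\infty,\tag{3.1}$$
*and $Z$ is recurrent if and only if $\sum_n1/(a_1(n)a_2(n))=\infty$.*

**Corollary 3.1** (directionally reinforced walks). *Consider a planar DRRW with persistence time $\tau$. Set $\Theta(n)=\mathbb E[\tau\wedge n]$ and $V(n)=\mathbb E[(\tau\wedge n)^2]$. The walk is recurrent if and only if $\sum_n\Theta(n)/(nV(n))=\infty$. Its embedded random walk is recurrent if and only if $\sum_n1/(nV(n))=\infty$.*

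| Model | $Z$ recurrent iff | $S$ recurrent iff |
|---|---|---|
| General | $\int 1/h=\infty$ | $\int W/h=\infty$ |
| Quadruple comb | $\sum\frac1{a_1a_2}=\infty$ | $\sum\frac{\Theta_1(a_1)+\Theta_2(a_2)}{a_1a_2}=\infty$ |
| DRRW | $\sum\frac1{nV(n)}=\infty$ | $\sum\frac{\Theta(n)}{nV(n)}=\infty$ |

*Table 1: Recurrence criteria.*

**Remark 3.1.** Start a recurrent comb walk from the state $a$. By the Hewitt–Savage law, the set of sites visited infinitely often is deterministic. It is non-empty, and removing the first excursion shows that it is invariant under translation by the atoms of $\nu_a$. If these generate $\mathbb Z^2$, every site is visited infinitely often.

#### Example of harmonic transitions

Let each new direction be uniform among the three others. Suppose that the switching probabilities lie in $[0,1)$, depend only on $n$ and on the current axis $i$, and equal $2/n-c_i/(n\log n)$ for large $n$, with $c_i>-1$. The tails are of order $n^{-2}(\log n)^{c_i}$. Hence $\Theta_i$ is bounded and $a_i(n)^2\asymp n(\log n)^{1+c_i}$. The walk is recurrent if and only if $c_1+c_2\le0$.

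#### Example of a recurrent DRRW with a transient embedded walk

Corollary 3.1 describes all counterexamples to the conjecture of [10], and shows that they have $\mathbb E[\tau]=\infty$. Here is one with $\mathbb P(\tau\ge n)=O(1/n)$.

Take a large integer $L_1$ and $L_{k+1}=\lceil\exp(L_k/k^2)\rceil$. Let $\mathbb P(\tau=L_k)=1/L_k$, and put the remaining mass at $1$. For $L_k\le n<L_{k+1}$ we have $\Theta(n)\asymp k$ and $V(n)\asymp L_k+n^2/L_{k+1}$. The sum of $1/(nV(n))$ over this range is of order $(\log L_{k+1})/L_k\asymp k^{-2}$. The two series therefore behave like $\sum k^{-1}$ and $\sum k^{-2}$.

### 3.2 Proof of the integral criterion

We single out two sets of frequencies:
$$\Gamma=\{\theta\in\Delta:\ G+|M|\le Q/2\},\qquad\mathcal R=\{\theta\in\Delta:\ G\ge Q/2\}.$$
We call those of $\Gamma$ *Gaussian*. Arithmetic resonances are confined to $\mathcal R$. Indeed, $\psi\ge Q/10$ wherever $G\le Q/2$, so Lemma 2.1 gives
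$$\operatorname{Re}\Psi_a\asymp|\Psi_a|\asymp h\ \text{ on }\Gamma,\qquad|\Psi_a|\asymp h\ \text{ on }\Delta\setminus\mathcal R.\tag{3.2}$$

The next statement is the main estimate of the paper.

**Proposition 3.1** (only Gaussian frequencies count). *For every state $a$,*
$$\int_{\Delta\setminus\Gamma}W\Big(\frac1h+\frac1{|\Psi_a|}\Big)\,d\theta<\infty .$$

Since $W\gtrsim1$ on $\Delta$, the same holds without the weight.

Now fix $a$, write $\Psi=\Psi_a$, and perform the successive excursions from $a$ at the epochs of a Poisson process of rate one. The position $\zeta_t$ at time $t$ has characteristic function $e^{-t\Psi}$.

Fourier analysis gives lower bounds for the time spent near a symmetric segment $[-y,y]$. However, a jump $y$ passes near the origin only if it starts near $[-y,0]$. The following proposition closes this gap.

**Proposition 3.2** (one-sided segments). *Let $e$ be an edge leaving $a$, and let $Y^e$ have law $\mu_e$ and be independent of $\zeta$. There is $r\ge1$ such that, for $t\ge1$,*
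$$\mathbb P\big(\zeta_t\in[-Y^e,Y^e]+B(1)\big)\lesssim\mathbb P\big(\zeta_t\in[-Y^e,0]+B(r)\big)+t^{-13/12}.$$

Both proofs are postponed to Section 4. We also need the usual concentration inequalities.

**Lemma 3.1** (concentration). *Let $m$ be a finite measure on $\mathbb R^2$ with Fourier transform $\hat m$. Let $K,\Lambda$ be centrally symmetric convex bodies with $|\theta\cdot z|\le k$ on $\Lambda\times K$, where $k\ge2$. With absolute constants $c,C>0$:*

1. $\sup_zm(z+K)\le Ck^2|\Lambda|^{-1}\int_\Lambda|\hat m|$;
2. *if $k=2$ and $\operatorname{Re}\hat m\ge0$ everywhere, then $m(K)\ge c|K|\int_\Lambda\operatorname{Re}\hat m$.*

*Proof.* The square of the characteristic function of the uniform law on $\Lambda/k$ is non-negative, and is at least $\cos^21$ on $K$. It is the Fourier transform of a density bounded by $k^2|\Lambda|^{-1}\mathbf 1_\Lambda$. Integrating its translates against $m$ gives the first claim.

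The function $g=|K/2|^{-1}\mathbf 1_{K/2}*\mathbf 1_{K/2}$ is at most $\mathbf 1_K$. Its Fourier transform is non-negative, integrable, and at least $|K/2|\cos^21$ on $\Lambda$. Fourier inversion in $\int g\,dm$ gives the second claim. ∎

*Proof of Theorem 3.1.* For $\lambda\ge0$ let $U_\lambda=\int_0^\infty e^{-\lambda t}\,\mathbb P(\zeta_t\in\cdot)\,dt$. Then $U_0=\sum_{n\ge0}\nu_a^{*n}$. For $\lambda>0$, the Fourier transform of $U_\lambda$ is $1/(\lambda+\Psi)$, which has positive real part. For fixed $r$, and uniformly in $x$, $z$ and $\lambda>0$, Lemma 3.1 gives
$$U_\lambda\big(z+[-x,x]+B(r)\big)\lesssim(1+|x|)\int_{\Lambda_x}\frac{d\theta}{|\lambda+\Psi|}.\tag{3.3}$$
This extends to $\lambda=0$ by monotone convergence. The second part of the lemma and (3.2) give
$$U_\lambda\big([-x,x]+B(1)\big)\gtrsim(1+|x|)\int_{\Lambda_x\cap\Gamma}\frac{d\theta}{\lambda+h}.\tag{3.4}$$

*The skeleton.* The mean occupation measure of $Z$ at the times when $C_n=a$ is a mixture of translates of $U_0$. By (3.3) with $x=0$, (3.2) and Proposition 3.1, its mass on $B(r)$ is at most a constant times
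$$\int_\Delta\frac{d\theta}{|\Psi|}\lesssim1+J_Z.$$
Summing over $a$ gives transience when $J_Z<\infty$.

If $J_Z=\infty$, then $\int_\Gamma d\theta/h=\infty$ by Proposition 3.1. Hence $U_0(B(1))=\infty$ by (3.4). The embedded random walk is then recurrent [4], and so is $Z$.

*Transience of $S$.* Given the past and $C_{n-1}=a$, the jump $Y_n$ has a fixed law bounded by $\mu/\pi(a)$. By (3.3) and (2.2), the mean number of segments that start in state $a$ and meet $B(r)$ is at most a constant times
$$\int_\Delta\frac{1+W}{|\Psi|}\,d\theta\lesssim1+J_S .$$
Thus $S$ is transient when $J_S<\infty$.

*Recurrence of $S$.* Suppose $J_S=\infty$, so that $\int_\Gamma W/h=\infty$. Define $W_e$ from $\mu_e$ as $W$ is defined from $\mu$. There is an edge $e=(a,b)$ for which the finite quantity
$$I_\lambda=\int_\Gamma\frac{W_e}{\lambda+h}\,d\theta$$
tends to infinity as $\lambda\downarrow0$. We may start the chain at $a$. Take $r$ from Proposition 3.2.

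Count the excursions that begin with $e$ and whose first segment meets $B(r)$. Let $N_\lambda$ be the number of those performed before an independent exponential time of rate $\lambda$. For a walk started at $z$,
$$\mathbb E_z[N_\lambda]=P(a,b)\int\mu_e(dy)\,U_\lambda\big(-z+[-y,0]+B(r)\big).$$

Since $\mu_e\ne\delta_0$, we have $W_e\gtrsim1$ near the origin. Hence (3.3), (3.2) and Proposition 3.1 give $\sup_z\mathbb E_z[N_\lambda]\lesssim1+I_\lambda$. Conversely, integrating Proposition 3.2 against $e^{-\lambda t}dt$ and using (3.4) gives $I_\lambda\lesssim1+\mathbb E_0[N_\lambda]$. For small $\lambda$, the strong Markov property then yields
$$\mathbb E_0[N_\lambda^2]\le\mathbb E_0[N_\lambda]\big(1+2\sup_z\mathbb E_z[N_\lambda]\big)\lesssim\mathbb E_0[N_\lambda]^2 .$$

By the Paley–Zygmund inequality, $\mathbb P_0(N_\lambda\ge\mathbb E_0[N_\lambda]/2)$ is bounded below, while $\mathbb E_0[N_\lambda]\to\infty$. So infinitely many segments meet $B(r)$ with positive probability. This event is invariant under finite permutations of the excursions, and the Hewitt–Savage law gives it probability one. ∎

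### 3.3 From integrals to series

*Proof of Theorem 3.2.* For $0\le\lambda\le1$ we have $|M(\lambda\theta)-\lambda M(\theta)|\le G(\theta)$ and $\lambda^2Q(\theta)\le Q(\lambda\theta)\le Q(\theta)$. Therefore
$$h(\lambda\theta)\le2h(\theta),\qquad h(\theta)\le12\,h(\theta/2).\tag{3.5}$$

Here $Y=(Y^1,Y^2)$ lies on the axes. Let $Q_i,M_i,W_i,h_i$ be the restrictions of $Q,M,W,h$ to the $i$th axis. Then $Q(\theta)=Q_1(\theta_1)+Q_2(\theta_2)$, and likewise for $M$ and $W$. Set $h^*(\theta)=h_1(\theta_1)+h_2(\theta_2)\ge h(\theta)$, and let $w$ stand for either $1$ or $W$.

We first show that $h$ can be replaced by $h^*$. Let $\mathcal D$ be a dyadic rectangle $\{s_i/2<|\theta_i|\le s_i,\ i=1,2\}$ in one quadrant, and let $s=(s_1,s_2)$. On $\mathcal D$ and on $\mathcal D/2$ we have $Q\asymp Q(s)$ and $h^*\asymp h^*(s)$. We claim that
$$\int_{\mathcal D\cap\Gamma}\frac{d\theta}h\lesssim\frac{|\mathcal D|}{h^*(s)}.\tag{3.6}$$

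This is clear if $h^*(s)\le8Q(s)$. Otherwise $|M_i(s_i)|\ge h^*(s)/4$ for some $i$. The function $M_i$ is Lipschitz on the corresponding side of $\mathcal D$, with $M_i'(\theta_i)=\mathbb E[Y^i;|\theta_iY^i|\le1]$ almost everywhere, and
$$|s_iM_i'(\theta_i)-M_i(s_i)|\le\mathbb P(|s_iY^i|>1)\le h^*(s)/8 .$$
So $M_i'$ has constant sign there, and modulus at least $h^*(s)/(8s_i)$. On $\mathcal D\cap\Gamma$ we have $|M_1+M_2|\le Q(s)/2$. Fixing the other coordinate, we find $|\mathcal D\cap\Gamma|\lesssim|\mathcal D|\,Q(s)/h^*(s)$, which proves (3.6).

The weight $w$ is non-increasing in $|\theta_1|$ and $|\theta_2|$. Hence (3.6) implies $\int_{\mathcal D\cap\Gamma}w/h\lesssim\int_{\mathcal D/2}w/h^*$. Summing over $\mathcal D$ and using Proposition 3.1, we see that $\int_{B(1)}w/h$ and $\int_{[0,1]^2}w/h^*$ diverge together.

Next, $h_i(1/m)=(V_i(m)+m|D_i(m)|)/m^2$. Apply (3.5) at $1/a_i(n)$ and, when $a_i(n)\ge2$, at $1/(a_i(n)-1)$. Within $[0,1]$ this gives
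$$\{h_i\le1/(24n)\}\subset[0,1/a_i(n)]\subset\{h_i\le2/n\}.$$
The number of $n$ such that $\theta_i\le1/a_i(n)$ for both $i$ therefore lies between $1/(24h^*(\theta))-1$ and $4/h^*(\theta)$. As $w$ is integrable, $\int_{[0,1]^2}w/h^*$ diverges together with
$$\sum_n\int_0^{1/a_1(n)}\!\!\int_0^{1/a_2(n)}w\,d\theta_2\,d\theta_1 .$$
Finally, $\int_0^{1/m}W_i=\mathbb E[|Y^i|\wedge m]/m=\Theta_i(m)/m$, which gives the two series. ∎

*Proof of Corollary 3.1.* Take for $C_n$ the direction of the $(n+1)$th run. The excursions $\mathtt{ene}$ and $\mathtt{ese}$ show that Assumption 2.1 holds. We have $D_i=0$, $\Theta_i=\Theta/2$ and $V_i=V/2$. So $a_1=a_2$, and
$$\#\{n:a_1(n)\le m\}=\lfloor2m^2/V(m)\rfloor\asymp m^2/V(m).$$
Let $f(m)$ be $\Theta(m)/m^2$ or $1/m^2$. Then $mf(m)$ is non-increasing and $m^2f(m)$ is non-decreasing, so $f(k)\asymp\sum_{m\ge k}f(m)/m$. It follows that $\sum_nf(a_1(n))\asymp\sum_mmf(m)/V(m)$. ∎

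## 4 Proofs of the postponed estimates

### 4.1 Non-Gaussian frequencies

Proposition 3.1 is unaffected by a dilation of the jumps and the corresponding contraction of $\Delta$. In this part we may therefore assume
$$\psi(\theta)\ge|\theta|^2\quad\text{on }\Delta.\tag{4.1}$$

For a unit vector $u$, consider the truncated variance
$$v_u(r)=Q(ru)/r^2=\mathbb E\big[(u\cdot Y)^2\wedge r^{-2}\big].$$
It is non-increasing in $r$, and at least $1/2$ for $r\le r_0$.

Set $p(x)=\mathbb P(|Y|\ge|x|)$. Since $\mathbb P(p(Y)\le s)\le s$,
$$\mathbb E\big[p(Y)^{-1/2}\big]\le2.\tag{4.2}$$
We also use that $\int du/q(u)=2\pi/\sqrt{\det q}$ for a positive definite quadratic form $q$.

**Lemma 4.1** (drift and large jumps). *One has $\int_\Delta W\,(G+|M|)\,h^{-2}\,d\theta<\infty$.*

*Proof.* Fix $u$. The functions $f_2(b)=b^2Q(u/b)$ and $f_1(b)=bM(u/b)$ are the second and first moments of $u\cdot Y$ clipped to $[-b,b]$. They are locally Lipschitz, with $f_2'=2b\,G(u/b)$ and $|f_1'|\le G(u/b)$ almost everywhere. Hence $f=f_2+b|f_1|=b^2h(u/b)$ satisfies
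$$f'(b)\ge b\,(G+|M|)(u/b).$$
The substitution $r=1/b$ gives
$$\int_0^\rho\frac{G+|M|}{h^2}(ru)\,r\,dr\le\int_{1/\rho}^\infty\frac{f'}{f^2}\,db\le\frac1{v_u(\rho)}.\tag{4.3}$$

Fix $x\ne0$ with $p(x)>0$. The radius of $\Lambda_x$ in direction $u$ is $\rho(u)=r_0\wedge|u\cdot x|^{-1}$. Writing $\bar y=y/|y|$, we have
$$4v_u(\rho(u))\ge1+p(x)|x|^2\,\mathbb E\big[(u\cdot\bar Y)^2\wedge(u\cdot\bar x)^2\ \big|\ |Y|\ge|x|\big].$$
Apply Jensen's inequality, and bound the maximum of the two resulting reciprocals by their sum. This gives
$$|x|\int\frac{du}{v_u(\rho(u))}\le\frac{16\pi|x|}{\sqrt{1+p(x)|x|^2}}\le16\pi\,p(x)^{-1/2}.$$
The lemma follows from (2.2), (4.3) and (4.2). ∎

**Lemma 4.2** (resonances along a ray). *Suppose that $\psi(ru)\ge\sigma^2r^2$ for $0<r\le\rho$, where $\sigma>0$ and $\rho\le r_0$. Then, with an absolute constant $C$,*
$$\int_0^\rho\mathbf 1_{\mathcal R}(ru)\,\frac{r\,dr}{\psi(ru)}\le\frac C{\sigma\sqrt{v_u(\rho)}}.$$

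*Proof.* Set $r_j=2^{-j}\rho$, $v_j=v_u(r_j)$ and $g_j=G(r_ju)$. Call $j\ge0$ *heavy* if $ru\in\mathcal R$ for some $r\in(r_{j+1},r_j]$. In that case
$$g_j\ge G(ru)\ge Q(ru)/2\ge r_j^2v_j/8.\tag{4.4}$$
The sequence $(v_j)$ is non-decreasing. For heavy $j\ge1$ we have $v_j-v_{j-1}\ge\frac34g_jr_j^{-2}\ge\frac3{32}v_j$. So it grows geometrically along the heavy indices, and
$$\sum_{j\text{ heavy}}v_j^{-1/2}\le Cv_0^{-1/2}.\tag{4.5}$$

Let $j$ be heavy and put $\xi=u\cdot Y$. For $r\in(r_{j+1},r_j]$,
$$2\psi(ru)\ge\sigma^2r_j^2/4+g_j\,\mathbb E\big[1-\cos(r\xi)\ \big|\ |\xi|>1/r_j\big].$$
For $A,B>0$, the integral of $1/(A+B(1-\cos))$ over one period is $2\pi/\sqrt{A(A+2B)}$. Counting periods, we get for $|s|>1/r_j$
$$\int_0^{r_j}\frac{dr}{A+B(1-\cos(rs))}\le\frac{(1+2\pi)\,r_j}{\sqrt{2AB}}.$$
Jensen's inequality and (4.4) now give
$$\int_{r_{j+1}}^{r_j}\frac{r\,dr}{\psi(ru)}\le\frac{Cr_j}{\sigma\sqrt{g_j}}\le\frac{C'}{\sigma\sqrt{v_j}}.$$
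Summing with (4.5) ends the proof. ∎

Taking $\sigma=1$ and $\rho=r_0$ gives $\int_{\mathcal R}d\theta/\psi<\infty$. This and (4.3) already suffice for the first part of Theorem 3.1. The weight $W$ requires a further argument.

**Lemma 4.3** (weighted resonances). *One has $\int_{\mathcal R}W/\psi\,d\theta<\infty$.*

*Proof.* Consider $x\ne0$ with $p(x)>0$; the other $x$ do not contribute to (2.2). For $t\ge1$ set
$$A_t(x)=\big\{y:\ |y|\ge|x|,\ \operatorname{dist}(y,[0,2x])\le\sqrt t\big\},\qquad t_x=\min\big\{t\ge1:\ \mu(A_t(x))\ge t^{-3/4}\big\}.$$
The minimum exists, because $\mu(A_t(x))$ is right-continuous in $t$ and increases to $p(x)$. Before time $t_x$, jumps resembling $x$ are rare. We split
$$\frac1\psi\le\Big(t_x\wedge\frac1\psi\Big)+\frac{\mathbf 1_{\{\psi\le1/t_x\}}}\psi$$
and treat the two terms separately in (2.2).

*Step 1: before time $t_x$.* Since $W$ is integrable on $\Delta$, the first term has a finite contribution provided that
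$$\int_1^\infty dt\int\mu(dx)\,\mathbf 1_{\{t<t_x\}}\,|x|\,\big|\{\theta\in\Lambda_x:\psi\le1/t\}\big|<\infty.\tag{4.6}$$

Fix $t\ge1$. Let $\Pi,\Pi'$ be independent Poisson point processes of intensity $t\mu$, with points counted with multiplicity. Let $\omega$ be the sum of the points of $\Pi$ minus the sum of those of $\Pi'$. Its characteristic function is $e^{-2t\psi}$. Apply Lemma 3.1(2) with
$$K_t(x)=[-x/3,x/3]+B(\sqrt t/3),\qquad\Lambda=\Lambda_x\cap B(t^{-1/2}).$$
In view of (4.1), we obtain
$$|x|\,\big|\{\theta\in\Lambda_x:\psi\le1/t\}\big|\lesssim t^{-1/2}\,\mathbb P(\omega\in K_t(x)).$$

Mecke's formula [9, Theorem 4.1] states that $\mathbb E\sum_{x\in\Pi}F(x,\Pi)=t\int\mathbb E[F(x,\Pi+\delta_x)]\,\mu(dx)$ for $F\ge0$. By this formula, the inner integral in (4.6) is at most a constant times $t^{-3/2}\mathbb E[N]$, where
$$N=\#\{x\in\Pi:\ x\neq 0,\ t<t_x,\ \omega-x\in K_t(x)\}.$$

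Let $x$ be a point of least norm among those counted by $N$, and let $y$ be another one. Then
$$\omega=(1+s)x+z=(1+s')y+z',\qquad|s|,|s'|\le1/3,\quad|z|,|z'|\le\sqrt t/3 .$$
Solving for $y$ shows that $y\in A_t(x)$.

Thus, if $N\ge2t^{1/4}+1$, some $x\in\Pi$ with $t<t_x$ has at least $2t^{1/4}$ other points of $\Pi$ in $A_t(x)$. For such an $x$ we have $t\mu(A_t(x))<t^{1/4}$. By Mecke's formula and the exponential Markov inequality, this event has probability at most $t\exp((e-3)t^{1/4})$. Since $N$ is at most the number of points of $\Pi$, the Cauchy–Schwarz inequality gives $\mathbb E[N]\lesssim t^{1/4}$. The inner integral in (4.6) is therefore $O(t^{-5/4})$, and (4.6) holds.

*Step 2: after time $t_x$.* Fix $x$, and write $t=t_x$, $L=|x|$ and $p=p(x)$. By (4.2), it suffices to prove that, uniformly in $x$,
$$I(x):=L\int_{\Lambda_x\cap\mathcal R\cap\{\psi\le1/t\}}\frac{d\theta}\psi\lesssim p^{-1/2}.\tag{4.7}$$

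To a bounded Borel set $A\subset\{|y|\ge L\}$ we attach the quadratic form
$$q_A(\theta)=\tfrac16\big(|\theta|^2+\mathbb E[(\theta\cdot Y)^2;\,Y\in A]\big).$$
It has two properties:

- $\det q_A\ge\mu(A)L^2/36$, because $\det(\mathrm{Id}+\Sigma)\ge\operatorname{tr}\Sigma$ for a non-negative symmetric matrix $\Sigma$.
- $\psi(\theta)\ge q_A(\theta)$ whenever $\theta\in\Delta$ and $|\theta\cdot y|\le3$ on $A$. This follows from (4.1) and $1-\cos s\ge s^2/5$.

Let $q=q_{A_t(x)}$, so that $\det q\ge t^{-3/4}L^2/36$. Consider the ellipse $\mathcal E=\{q\le1/t\}$ and the convex body
$$\Omega=\Lambda_x\cap B(t^{-1/2})\cap\mathcal E .$$
Let $\rho(u)$ be the radius of $\Omega$ in direction $u$. On $\Lambda_x\cap B(t^{-1/2})$ we have $|\theta\cdot y|\le3$ for all $y\in A_t(x)$, hence $\psi\ge q$. Together with (4.1), this shows that the domain of integration in (4.7) lies in $\Omega\cap\mathcal R$.

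We distinguish two cases according to the mass of
$$A'=\{y:\ |y|\ge L,\ |\theta\cdot y|\le1\text{ for all }\theta\in\mathcal E\}.$$

*Case $\mu(A')\ge p/2$.* On $\Omega$ we have $\psi\ge q_{A'}$, so $v_u(\rho(u))\ge q_{A'}(u)/2$ by (2.1). Lemma 4.2 with $\sigma^2=q_{A'}(u)$ gives
$$I(x)\lesssim L\int\frac{du}{q_{A'}(u)}=\frac{2\pi L}{\sqrt{\det q_{A'}}}\lesssim p^{-1/2}.$$

*Case $\mu(A')<p/2$.* Identify $q$ with its matrix and set $F=(tq)^{-1/2}$, so that $\mathcal E=F(B(1))$. The boundary point of $\mathcal E$ in direction $u$ is $u/\sqrt{tq(u)}=Fw$ for a unit vector $w$. The map $u\mapsto w$ is a diffeomorphism of the circle, with $dw=\sqrt{\det q}\,du/q(u)$.

Since $\Omega\subset\mathcal E$, the monotonicity of $v_u$ gives $v_u(\rho(u))\ge t\,q(u)\,Q(Fw)$. We also have $v_u(\rho(u))\ge q(u)/2$. Hence
$$v_u(\rho(u))\ge\tfrac12\,q(u)\,\big(tQ(Fw)\big)^{3/4}.$$
Lemma 4.2 with $\sigma^2=q(u)$ gives
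$$I(x)\lesssim\frac{L\,t^{-3/8}}{\sqrt{\det q}}\int Q(Fw)^{-3/8}\,dw\le6\int Q(Fw)^{-3/8}\,dw .$$

The set $A''=\{|y|\ge L\}\setminus A'$ has mass at least $p/2$, and $|Fy|>1$ on it. Therefore
$$Q(Fw)\ge\frac p2\,\mathbb E\Big[\Big(w\cdot\frac{FY}{|FY|}\Big)^2\ \Big|\ Y\in A''\Big].$$
Jensen's inequality yields $I(x)\lesssim p^{-3/8}\int_0^{2\pi}|\cos\alpha|^{-3/4}\,d\alpha\lesssim p^{-1/2}$. This proves (4.7). ∎

*Proof of Proposition 3.1.* On $\Delta\setminus\Gamma$ we have $h\le3(G+|M|)$. So $\int_{\Delta\setminus\Gamma}W/h<\infty$ by Lemma 4.1. By Lemma 2.1 and (3.2), we have $1/|\Psi_a|\lesssim\mathbf 1_{\mathcal R}/\psi+1/h$ on $\Delta$. Lemma 4.3 completes the proof. ∎

### 4.2 One-sided segments

In this part $t$ is large and $l=t^{1/3}$.

**Lemma 4.4** (small translations). *There is $r_1$ such that, for all large $t$, all compact sets $A$ and all $|w|\le5l$,*
$$\mathbb P(\zeta_t\in A)\lesssim\mathbb P\big(\zeta_t\in A+w+B(r_1)\big)+t^{-3}.$$

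*Proof.* Let $\nu'$ be the restriction of $\nu_a$ to a disc $B(R)$, with $R\ge1$ so large that $\Sigma=\int yy^{\top}\nu'(dy)$ is invertible. Conditioning on the larger jumps, we may replace $\zeta$ by the compound Poisson process $\zeta'$ with jump measure $\nu'$.

Set $\Phi(\eta)=\int(e^{\eta\cdot y}-1)\,\nu'(dy)$ and $m=\nabla\Phi(0)$. The exponential Markov inequality gives $\mathbb P(|\zeta'_t-tm|>t^{2/3})\lesssim t^{-3}$.

Let $|z-tm|\le t^{2/3}+1$. The inverse function theorem provides $\eta=O(1/l)$ with $t\nabla\Phi(\eta)=z$. Let $\mathbb P^\eta$ have density $\exp(\eta\cdot\zeta'_t-t\Phi(\eta))$ with respect to $\mathbb P$. Under $\mathbb P^\eta$, the characteristic function of $\zeta'_t-z$ is
$$\varphi(\theta)=\exp\Big(t\int(e^{i\theta\cdot y}-1-i\theta\cdot y)\,e^{\eta\cdot y}\,\nu'(dy)\Big).$$
For $|\theta|\le1/R$ we have $|\varphi(\theta)|\le e^{-ct|\theta|^2}$. For fixed $\theta$, we have $\varphi(\theta/\sqrt t)\to e^{-\theta\cdot\Sigma\theta/2}$ uniformly in $z$.

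Let $g$ be a Schwartz function whose Fourier transform is supported in $B(1/R)$. Since $l=o(\sqrt t)$, Fourier inversion and dominated convergence give
$$t\,\mathbb E^\eta[g(\zeta'_t-z-w)]\longrightarrow\frac{\int g}{2\pi\sqrt{\det\Sigma}},$$
uniformly in $z$ and in $|w|\le5l$.

Choose a real Schwartz function $k$ with $k\ge1$ on $B(1)$ and with Fourier transform supported in $B(1/(2R))$. Apply the limit to $g=k^2$, and to $g(y)=k(y)^2(1-|y|^2/s^2)$ with $s\ge1$ so large that $\int g>0$. We obtain
$$\mathbb P^\eta\big(\zeta'_t\in z+B(1)\big)\lesssim1/t\lesssim\mathbb P^\eta\big(\zeta'_t\in z+w+B(s)\big).$$
Since $|\eta|\,l=O(1)$, the density varies by a bounded factor over $z+B(5l+s)$. The comparison between the two outer probabilities therefore also holds under $\mathbb P$.

Sum it over the points $z\in\mathbb Z^2$ within distance one of $A\cap(tm+B(t^{2/3}))$. The discs $z+w+B(s)$ have bounded overlap, and the lemma follows with $r_1=s+1$. ∎

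*Proof of Proposition 3.2.* Set $r=r_1+1$ and $f(y)=\mathbb P(\zeta_t\in[-y,0]+B(r))$. It suffices to bound $\mathbb P(\zeta_t\in[0,Y^e]+B(1))$ for large $t$.

If $|y|\le l$, Lemma 4.4 with $w=-y$ gives $\mathbb P(\zeta_t\in[0,y]+B(1))\lesssim f(y)+t^{-3}$.

Now let $|y|>l$. The set $[0,y]+B(l)$ contains at least $cl$ disjoint translates of $[0,y]+B(r)$, by vectors orthogonal to $y$ of norm at most $l$. The set $[-y,0]+B(3l)$ is covered by $O(l)$ translates of $[-y,0]+B(1)$, by vectors of norm at most $5l$. Lemma 4.4 therefore gives
$$\mathbb P\big(\zeta_t\in[0,y]+B(1)\big)\lesssim l^{-1}\,\mathbb P\big(\zeta_t\in[0,y]+B(l)\big)+t^{-3},$$
$$l^{-1}\,\mathbb P\big(\zeta_t\in[-y,0]+B(3l)\big)\lesssim f(y)+t^{-3}.$$
Since $l^{-1}t^{-3/4}=t^{-13/12}$, it remains to prove
$$\mathbb P\big(|Y^e|>l,\ \zeta_t\in[0,Y^e]+B(l)\big)\lesssim\mathbb P\big(|Y^e|>l,\ \zeta_t\in[-Y^e,0]+B(3l)\big)+t^{-3/4}.\tag{4.8}$$
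The idea is to replace the independent jump $Y^e$ by one of the jumps already contained in $\zeta_t$.

Define $H(z)=\{|y|>l\}$ if $|z|\le2l$, and otherwise
$$H(z)=\big\{y:\ |y|\ge|z|-l,\ \operatorname{angle}(y,z)\le\arcsin(l/|z|)\big\}.$$
Projecting $z$ on the ray through $y$ shows that
$$\{y:|y|>l,\ z\in[0,y]+B(l)\}\subset H(z)\subset\{y:|y|>l,\ z\in[0,y]+B(2l)\}.\tag{4.9}$$

Call *polar rectangle* a product of two intervals in polar coordinates. Each $H(z)$ is a disjoint union of at most two polar rectangles. Cut each polar coordinate at its $\mu_e$-quantiles of orders $j/\lceil t\rceil$. This produces $O(t)$ points and open intervals, each open interval having mass at most $1/t$. Hence there is a family $\mathcal F$ of $O(t^4)$ polar rectangles, including the empty set, such that every polar rectangle contains a member of $\mathcal F$ whose $\mu_e$-mass is smaller by at most $4/t$.

Fix a first-return path from $a$ that begins with $e$. Mark an excursion if it follows this path and if the sum $Y'$ of its jumps after the first satisfies $|Y'|\le r_2$. Here $r_2$ is large enough for the marking probability $\kappa$ to be positive. The first jumps of the excursions marked before time $t$ form a Poisson process $\Pi$ of intensity $\kappa t\mu_e$.

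A Poisson variable of mean $m$ is at most $m/2$ with probability at most $e^{-m/8}$. So, outside an event of probability $O(t^4e^{-t^{1/4}/8})$, every $H\in\mathcal F$ satisfies $\kappa t\mu_e(H)\le2\Pi(H)+t^{1/4}$. Outside the same event,
$$\kappa t\,\mu_e(H(z))\le2\,\Pi(H(z))+2t^{1/4}+8\qquad\text{for all }z .$$

Take $z=\zeta_t$, take expectations, and apply Mecke's formula to the marked excursions. With $(Y^e,Y')$ drawn from an independent marked excursion, we get
$$\mathbb P\big(Y^e\in H(\zeta_t)\big)\le2\,\mathbb P\big(Y^e\in H(\zeta_t+Y^e+Y')\big)+O(t^{-3/4}).$$
By (4.9), the left side dominates that of (4.8). The event on the right implies $|Y^e|>l$ and $\zeta_t\in[-Y^e,0]+B(2l+r_2)$. This proves (4.8) as soon as $l\ge r_2$. ∎

## 5 Comparison and perturbation results

In the plane, making the tails lighter cannot destroy the recurrence of a symmetric random walk. By [14], this fails on the line.

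**Proposition 5.1** (comparison). *Let $Z$ and $\widetilde Z$ satisfy Assumption 2.1, with $\widetilde Y$ symmetric. Suppose that for some $k\ge1$, all unit vectors $u$ and all $s\ge k$,*
$$\mathbb P(|u\cdot\widetilde Y|>s)\le k\,\mathbb P(k|u\cdot Y|>s).$$
*If $Z$ is recurrent, then so is $\widetilde Z$.*

*Proof.* We have $Q(ru)=r^2\int_0^{1/r}2s\,\mathbb P(|u\cdot Y|>s)\,ds$. Near the origin this gives
$$\widetilde h(\theta)=\widetilde Q(\theta)\le k^2|\theta|^2+kQ(k\theta)\lesssim h(\theta),$$
and Theorem 3.1 applies. ∎

The next statement is the planar counterpart of the result of [2] on tails of the same order.

**Proposition 5.2** (tails of the same order). *Consider two quadruple comb walks satisfying Assumption 2.1, each with $\mathcal T_{\mathtt e}=\mathcal T_{\mathtt w}$ and $\mathcal T_{\mathtt n}=\mathcal T_{\mathtt s}$. If $\mathcal T_\ell\asymp\widetilde{\mathcal T}_\ell$ for every $\ell$, then $S$ and $\widetilde S$ have the same type.*

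*Proof.* We have $\widetilde\Theta_i\asymp\Theta_i$, and $\widetilde a_i(n)\le a_i(kn)$ for some integer $k$. The general term of (3.1) is non-increasing in $a_1$ and $a_2$, hence in $n$. So divergence for $S$ implies divergence for $\widetilde S$. The two walks play symmetric roles. ∎

**Proposition 5.3** (criteria on the norm). *Let $V(s)=\mathbb E[(|Y|\wedge s)^2]$.*

1. *If $\int_1^\infty ds/(s\sqrt{V(s)})<\infty$, then $Z$ is transient.*
2. *If $\mu$ is invariant under a rotation other than $\pm\mathrm{Id}$, then $Z$ is recurrent if and only if $\int_1^\infty ds/(sV(s))=\infty$.*

*Proof.* The quadratic form $q_s(u)=\mathbb E[(|Y|\wedge s)^2(u\cdot\bar Y)^2]$ has trace $V(s)$, and $q_s(u)\le v_u(1/s)\le V(s)$.

For large $s$ we have $v_u(1/s)\gtrsim1+q_s(u)$, so $\int du/v_u(1/s)\lesssim V(s)^{-1/2}$. Since
$$J_Z\le\int_1^\infty\frac{ds}s\int\frac{du}{v_u(1/s)},$$
the first claim follows.

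Under the hypothesis of the second claim, $q_s(u)=V(s)/2$ for all unit $u$, and $\mathbb E[Y;|Y|\le s]=0$. Hence $|M(u/s)|\le\mathbb P(|Y|>s)\le V(s)/s^2$. It follows that $h(u/s)\asymp V(s)/s^2$, which gives the criterion. ∎

In particular, a genuinely two-dimensional random walk is transient as soon as $\mathbb P(|Y|>s)\ge s^{-2}(\log s)^{1+\varepsilon}$ for some $\varepsilon>0$ and all large $s$. The exponent is sharp. Take symmetric jumps along the axes, of length one vertically and with tail of order $s^{-2}\log s$ horizontally. Then $h(\theta)\asymp\theta_1^2\log^2|\theta_1|+\theta_2^2$ near the origin, and $J_Z=\infty$.

#### Example of a recurrent persistent walk with arbitrarily heavy tails

No such bound holds for $S$, because of the weight $W$. Let each new direction be uniform among the three others, and let the vertical runs have length one. Let the horizontal runs have length $L_k$ with probability $p_k$, where $p_{k+1}=p_k\exp(-p_k^{-1/2})$ and $p_1$ is chosen so that $\sum p_k=1$. We only require $p_{k+1}L_{k+1}^2\ge2p_kL_k^2$. The lengths may thus grow as fast as we wish, and the horizontal tail may decay arbitrarily slowly.

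We have $V_1(m)\le p_kL_k^2+p_{k+1}m^2$ and $a_2(n)\asymp\sqrt n$. For $1/p_k\le n\le1/(2p_{k+1})$, it follows that $a_1(n)\le\lceil L_k\sqrt{2np_k}\rceil$. Since $\Theta_1(m)/m$ is non-increasing, $\Theta_1(a_1(n))/a_1(n)\gtrsim\sqrt{p_k/n}$. For large $k$, this range of $n$ contributes to (3.1) at least a constant times
$$\sqrt{p_k}\,\log(p_k/p_{k+1})=1.$$
Hence $S$ is recurrent.
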